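\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\SOrb}{\mathcal{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}[1]{{}^{t}\!#1}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{prob}[prop]{Problem}
\newtheorem{thms}[prop]{Theorem$^\ast$}
\newtheorem{props}[prop]{Proposition$^\ast$}
\newtheorem{cors}[prop]{Corollary$^\ast$}

\begin{document}

\title[Algebraic cusp forms of any rank and any conductor]{Algebraic cusp forms of classical groups\\ of any rank and any conductor}
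\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an exact formula for the number of polarized, algebraic regular, cuspidal automorphic representations of $\GL_n$ over $\Q$ with prescribed weights, conductor, central character and root number. There is no restriction on $n$, on the weights or on the conductor. The formula is an identity between Dirichlet series in the conductor. Its Euler factors are given in closed form for $p>n+1$; the remaining ones form, for each $n$, a finite list of computable rational functions. The main new tool is a quadratic Gauss sum on the space of bilinear forms, whose twisted traces detect the conductor. The results depend on Arthur's endoscopic classification.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A counting problem}
Let $\pi$ be a cuspidal automorphic representation of $\GL_n$ over $\Q$. It is \emph{polarized} if $\pi^\vee\simeq\pi\otimes|\cdot|^w$ for an integer $w$. It is \emph{algebraic regular}, with \emph{weights} $k_1>\dots>k_n$, if the eigenvalues of the infinitesimal character of $\pi_\infty$ are the distinct integers $-k_i$.

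\begin{prob}\label{pb}
Find the number $\N(k_1,\dots,k_n;M)$ of polarized, algebraic regular $\pi$ with weights $k_1>\dots>k_n$ and conductor $M$.
\end{prob}

\subsection{Earlier work}
The main theorem of Chenevier and Renard \cite{CR} answers this question for $M=1$, $n\le 8$ and $n\ne7$. Ta\"ibi \cite{Tai} then obtained a formula for $M=1$ and every $n$. It involves rational numbers called masses, for which he gave an algorithm. These masses are tabulated for $n\le17$ \cite{Tai,CT}.

For $M>1$, the case $n=2$ is classical \cite{Mar,SZ}. The case where $n=4$, $w$ is odd and $M$ is squarefree follows from the work of Ibukiyama and Kitayama \cite{IK}. In general rank, Dalal and Gerbelli-Gauthier \cite{DG} study the asymptotics of the count, and of the root numbers, when $M$ is fixed and the weights tend to infinity. The test function with which they count is obtained from an abstract Paley--Wiener theorem, and they point out the lack of information on its orbital integrals.

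\subsection{The main result}
A star indicates that a statement depends on Arthur's classification \cite{Art13}; see \cite{AGIKMS} for the status of that work, which assumes the twisted weighted fundamental lemma.

\begin{thms}\label{main}
For every $n$, the numbers $\N(k_1,\dots,k_n;M)$ are given by an explicit, computable formula, valid for all weights and all $M\ge1$. The same holds when the central character and the root number are prescribed as well.
\end{thms}

The formula is stated in Theorems~\ref{global} and~\ref{local}. For $M=1$ it is Ta\"ibi's formula.

\subsection{The three types}
We replace $\pi$ by its self-dual twist $\pi\otimes|\cdot|^{w/2}$. Its infinitesimal character is then a set $W=-W$ of $n$ elements, and its central character $\chi$ is trivial or quadratic. Put $r=[n/2]$. By \cite[Thms.~1.4.1, 1.4.2]{Art13}, $\pi$ comes from the following quasi-split group $H$.
\[
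\begin{array}{c|c|c|c}
\text{type}&W&\chi&H\\\hline
{\rm S}&W\subset\frac12+\Z&\chi=1&\SO_{2r+1}\\
{\rm O}&W\subset\Z\smallsetminus\{0\}&\chi_\infty(-1)=(-1)^r&\SO_{2r}\text{ of discriminant }\chi\\
{\rm O}^\ast&0\in W\subset\Z&\text{arbitrary}&\Sp_{2r}
\end{array}
\]
In the last two types the root number is $1$ \cite[Thm.~1.5.3]{Art13}. In type S it is the product of $\eps_f(\pi)=\prod_p\eps(\frac12,\pi_p)$ and of the signs $(-1)^{y+1/2}$, for $0<y\in W$. Let $e\in\{0,1\}$, with $e=0$ unless the type is S. We have to determine the formal Dirichlet series
\[
\N^e(W,\chi;s)=\sum_\pi\eps_f(\pi)^e\operatorname{cond}(\pi)^{-s}.
\]
It is zero if $\chi$ is not as in the table, and it equals $\operatorname{cond}(\chi)^{-s}$ if $n=1$.

\subsection{The formula}\label{formula}
Let $\gamma$ be a stable class of $\R$-elliptic elements of finite order of $H(\Q)$. Let $\iota(\gamma)\in\{1,2\}$ be the number of components of its centralizer. Let $L(\gamma)$ be the value at $0$ of the $L$-function of the motive of its connected centralizer \cite{Gro}. It is a product over the factors of this group:
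\begin{itemize}
\item $\SO_{2j+1}$ or $\Sp_{2j}$ gives $\prod_{i\le j}\zeta(1-2i)$;
\item $\SO_{2j}$ of discriminant $\eta$ gives $L(1-j,\eta)\prod_{i<j}\zeta(1-2i)$;
\item ${\rm U}_j$ relative to a cyclotomic extension $E/E^+$ gives $\prod_{i\le j}L(1-i,\eta_{E/E^+}^i)$.
\end{itemize}
Let $\Pi_H$ be a discrete series packet of $H(\R)$ with infinitesimal character $W$, and let $\tau(H)$ be the Tamagawa number. The pair $(|\Pi_H|,\tau(H))$ is $(2^r,1)$ if $H$ is symplectic and $(\binom r{[r/2]},2)$ otherwise. Set
\begin{equation}\label{massH}
{\rm m}_H(\gamma;s)=\frac{|\Pi_H|\,\tau(H)\,L(\gamma)}{2^r\,\iota(\gamma)}\prod_pS_p(\gamma;p^{-s}),
\end{equation}
where $S_p$ is the power series defined in \S\ref{secorb} and described in Theorem~\ref{local}. For $r=0$ we put ${\rm m}_H=\operatorname{cond}(\chi)^{-s}$.

For an $\R$-elliptic element $g$ of finite order of $\GL_k(\Z)$, with $k\le2$, set
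\begin{equation}\label{massGL}
{\rm m}_{\GL_k}(g;s)=\frac{\mu(g)}{\zeta(2s)^{k+1}}\sum_{M\ge1}\frac{|\{v\in(\Z/M)^k:\ gv=(-1)^ev\}|}{M^{2s}},
\end{equation}
with an extra factor $\chi_\infty(\det g)$ in type ${\rm O}^\ast$. Here $\mu(g)=\frac12$ if $k=1$. If $k=2$, then $\mu(g)$ is $-\frac1{24}$ for $g=\pm1$, is $\frac14$ for order $4$, and is $\frac16$ for order $3$ or $6$.

The cuspidal Levi subgroups of $H$ have the form $L=\GL_1^i\times\GL_2^j\times H'$, where $H'$ is a group of the table with the same type and the same $\chi$. Define ${\rm m}_L$ as the product of the corresponding series \eqref{massH} and \eqref{massGL}, and put
\begin{equation}\label{T}
{\rm T}^e(W,\chi;s)=\frac{(-1)^{q(H)}}{|\Pi_H|}\sum_{L}\frac{(-1)^{i+j}}{|W(H,L)|}\sum_\gamma\Phi_L(\gamma,W)\,{\rm m}_L(\gamma;s).
\end{equation}
In this sum $L$ is taken up to conjugacy, $W(H,L)$ is its Weyl group, and $\gamma$ runs over the stable $\R$-elliptic classes of finite order in $L(\Q)$. The integer $2q(H)$ is the dimension of the symmetric space. The function $\Phi_L$ is that of \cite[\S4]{Art89}, namely the continuous extension of $(-1)^{q(H)}|D^H_L|^{1/2}\sum_{\Pi_H}\Theta_\pi$. For $L=H$ it is the finite-dimensional character with infinitesimal character $W$. In general it is an explicit combination of finite-dimensional characters of $L$; see \cite{GKM} and \cite[\S3.3]{Tai}.

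A \emph{decomposition} of $(W,\chi)$ is a set of triples $(W_i,d_i,\chi_i)$, $1\le i\le k$, with $W_i=-W_i$ non-empty and $d_i\ge1$, such that:
\begin{itemize}
\item $W$ is the disjoint union of the sets $W_i+\frac{d_i-1}2-l$, for $0\le l<d_i$;
\item $\prod_i\chi_i=\chi$, and $\chi_i=1$ whenever $d_i>1$.
\end{itemize}
Put $n_i=|W_i|$, and let $\nu$ be the sum of the $n_i$ with $d_i$ even. It is even unless the type is S. The \emph{sign} of the decomposition is
\[
{\rm sgn}=(-1)^{q}\,\chi_\infty(-1)^{[\nu/2]}\prod_{\substack{d_i\text{ even}\\ d_j\text{ odd}}}\ \prod_{\substack{(y,z)\in W_i\times W_j\\ y+z>0}}(-1)^{(y+z+\frac12)\min(d_i,d_j)},
\]
where
\begin{equation}\label{q}
q=\sum_i[n_i/2]\,[d_i^2/4]+\sum_{n_i\text{ odd}}\binom{[d_i/2]+1}2 .
\end{equation}
Write $\N_1(W)$ for the first coefficient of $\N^0(W,1;s)$. Set $Z_{2l}=\zeta(2s)^{-l}$ and $Z_{2l+1}=Z_{2l}\prod_p(1-(-1)^ep^{-s})$.

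\begin{thms}\label{global}
For $n\ge2$, the following identity holds, the exponent $e+\nu$ being read modulo $2$:
\[
{\rm T}^e(W,\chi;s)=\sum_{\text{\rm decompositions}}\frac{\rm sgn}{2^{k-1}}\prod_{d_i=1}\N^{e+\nu}(W_i,\chi_i;s)\prod_{d_i>1}\N_1(W_i)\,Z_{n_i(d_i-1)} .
\]
\end{thms}

The decomposition $\{(W,1,\chi)\}$ contributes $\N^e(W,\chi;s)$, and the other ones only involve smaller $n$.

\subsection{The Euler factors}\label{euler}
To $\gamma\in H$ we attach a semisimple class $\sigma$ in $\GL_n$. Its eigenvalues are those of $-\gamma$ with one $-1$ removed in type S, those of $\gamma$ in type O, and those of $\gamma$ with one $1$ added in type ${\rm O}^\ast$. Let $2\alpha$ and $h$ be the multiplicities of $-1$ and $1$ in $\sigma$, and let $\beta=[h/2]$. We also use the following invariants, discriminants being viewed as quadratic characters.
\begin{itemize}
\item Type S: $\eta$ and $\eta'$ are the discriminants of ${\rm Ker}(\gamma+1)$ and ${\rm Im}(\gamma-1)$.
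\item Type O: $\eta$ and $\eta'$ are the discriminants of ${\rm Ker}(\gamma-1)$ and ${\rm Ker}(\gamma+1)$.
\item Type ${\rm O}^\ast$: $P=(-1)^{r-\beta}\det(1-\gamma\,|\,{\rm Im}(\gamma-1))$.
\end{itemize}
Conductor exponents at $p$ are denoted by $a(\cdot)$.

\begin{thms}\label{local}
Let $N$ be an even integer such that $\gamma^N=1$.

{\rm(i)} If $p\nmid N$, then $S_p(\gamma;x)/(1-x^2)^r$ is given by the following table, where $\eta(p)=0$ if $\eta$ is ramified at $p$:
\[
\renewcommand{\arraystretch}{2.3}
\begin{array}{l|c|l}
{\rm S},\ e=0&\dfrac{1-x}{1-\eta'(p)\,p^{\alpha}x}&\text{but $0$ if $a(\eta)>0$}\\
{\rm S},\ e=1&x^{a(\eta)}\,\dfrac{1-\eta(p)\,p^{\beta-1}x^2}{1-p^{2\beta-1}x^2}&\\
{\rm O}&x^{a(\eta)}\,\dfrac{1-\eta(p)\,p^{\beta-1}x^2}{1-p^{2\beta-1}x^2}&\text{but $0$ if $a(\eta')>0$}\\
{\rm O}^\ast&(\chi_p(P)\,p^\beta x)^{a(\chi)}\,\dfrac{1-x^2}{1-p^{2\beta}x^2}&
\end{array}
\]

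{\rm(ii)} Put $\kappa=2\alpha$ in the first of these four cases, and $\kappa=h-1$ in the others. For every $p$, the series $(1-p^\kappa x^2)S_p(\gamma;x)$ is a polynomial of degree at most $n+2v_p(2N)+5$. It is computable by a finite enumeration of lattices.
\end{thms}

Part (i) applies to every $p>n+1$. For $p\le n+1$, the factor $S_p$ only depends on $\chi_p$ and on the stable class of $\gamma$ over $\Q_p$, which leaves finitely many possibilities. Hence one finite computation, depending on $n$ alone, gives the formula for all weights and all conductors. By (i), each coefficient of \eqref{T} is a finite sum. So Theorem~\ref{main} follows from Theorems~\ref{global} and~\ref{local}, by induction on $n$ and by summing over the $\chi$ of conductor dividing $M$.

\begin{cors}\label{cor}
Let $W$ be of type {\rm S}, with $\frac12\notin W$. Then $\N^0(W,1;s)$ is a polynomial in $\zeta(s)^{-1}$, $\zeta(2s)^{-1}$, $\zeta(2s-1)$, $\zeta(2s-2)$ and finitely many $L(s-\alpha,\eta')$, whose coefficients are rational functions of the $p^{-s}$ with $p\le n+1$. When $M$ is prime to $(n+1)!$, the only constants needed to count the forms of conductor $M$ are the level one masses, which are in \cite{Tai,CT} for $n\le16$.
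\end{cors}

We do not obtain a closed expression for the factors at the primes $p\le n+1$. Their constant terms are the local factors of Ta\"ibi's masses, so this difficulty is already present in level one.

\subsection{Methods and proofs}
The global strategy is that of \cite{Tai}: we combine Arthur's $L^2$-Lefschetz formula with his classification. The new input is local. In \S\ref{sectest} we study two families of functions on bilinear forms. The first comes from the Rankin--Selberg theory of $\GL_n\times\GL_{n-1}$. It is due to Dalal and Gerbelli-Gauthier \cite{DG}, who computed its traces on generic representations. The second is a Gauss sum and comes from $\GL_n\times\GL_n$; it replaces their Paley--Wiener argument. To reach all weights, we also compute the traces of both families on non-tempered parameters.

In \S\ref{secorb} we compute the stable orbital integrals of the transfers at all elements of finite order. A germ argument of the kind used there appears in \cite{DG} for the identity element. We conclude in \S\ref{secglobal}, and compare with known results in \S\ref{secex}.

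\section{Test functions for the conductor}\label{sectest}

\subsection{Standard modules}
Fix a prime $p$ and a character $\psi_0$ of $\Q_p$ with kernel $\Z_p$. Write $\eps(\cdot)=\eps(\frac12,\cdot,\psi_0)$. Let $K=\GL_n(\Z_p)$, of volume $1$, and let $K_c\subset K$ be the group of matrices whose last row is $(0,\dots,0,1)$ modulo $p^c$.

Let $I$ be a standard module of $\GL_n(\Q_p)$. It is isomorphic to its Whittaker model, and its Whittaker functions are determined by their restrictions to the mirabolic subgroup \cite{JS}. Moreover
\begin{equation}\label{reeder}
\sum_c\dim I^{K_c}\,x^c=x^{a(I)}(1-x)^{-n}.
\end{equation}
This is proved in \cite{JPS81,Ree} for irreducible $I$. The general case follows, since neither side changes under unramified twists of the inducing data. Standard modules form a basis of the Grothendieck ring of the general linear groups, stable under products. Therefore
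\[
R(\pi;x)=(1-x)^n\sum_c\dim\pi^{K_c}\,x^c
\]
defines a ring homomorphism. The next lemma is also a consequence of \cite{AKY}.

\begin{lemma}\label{speh}
Let $\delta$ be an essentially square-integrable representation which is not an unramified character, and let $d\ge2$. Then $R({\rm Speh}(\delta,d);x)=0$.
\end{lemma}

\begin{proof}
Say that $\delta$ is attached to a segment of length $l$ on the supercuspidal $\rho$. By \cite{Tad}, ${\rm Speh}(\delta,d)$ is the determinant of a $d\times d$ matrix whose $(i,j)$ entry is attached to a segment of length $l+i-j$. On a segment of length $l'$, the value of $R$ is $x^{l'a(\rho)}$ if $a(\rho)>0$ and $l'\ge0$. It is $x^{l'-1}$ if $a(\rho)=0$ and $l'\ge1$. In the second case we have $l\ge2$. So in both cases the last two rows become proportional.
\end{proof}

\subsection{Two functions on bilinear forms}
We view twisted $\GL_n$ as the set of nondegenerate bilinear forms $B$ on $\Q_p^n$, with the action $B\mapsto\tp gBg$. Let $J$ be the antidiagonal matrix with $J_{i,n+1-i}=(-1)^{n-i}$. If $I$ is the standard module of a self-dual representation, its Whittaker-normalized extension acts on Whittaker functions by
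\[
(\widetilde I(B)\mathcal W)(g)=\mathcal W(J^{-1}\,\tp g^{-1}B).
\]
It induces Arthur's extension of the Langlands quotient \cite[\S2.2]{Art13}.

For $c\ge0$ we define two functions, which vanish outside the indicated sets. If $B\in K$, put
\[
f^n_c(B)=p^{-cn/2}\sum_{v\in(\Z/p^c)^n}\psi_0\bigl(p^{-c}B(v,v)\bigr).
\]
If $B$ is integral and $v_p(\det B)=c$, put
\[
f^{n-1}_c(B)=\bigl|\{v\in(\Z/p^c)^n:\ Bv\equiv\tp Bv\equiv0\bmod p^c,\ B(v,v)\equiv p^c\bmod p^{2c}\}\bigr|.
\]
Set $D_{2j-1}(x)=(1-x^2)^j$ and $D_{2j}(x)=(1-x)(1-x^2)^j$.

\begin{prop}\label{trace}
Let $I$ be as above, with central character $\omega$. For $m\in\{n-1,n\}$,
\[
\sum_c\omega(p)^c\tr\widetilde I(f^m_c)\,x^c=\eps(I)^m\,x^{a(I)}/D_m(x).
\]
\end{prop}

\begin{proof}
Put $a=a(I)$. We first write $\tr\widetilde I(f_c^m)$ as the trace of an operator $\theta_c$ on a space $E_c(I)$.

For $m=n-1$, take $E_c(I)=I^{K_c}$ and $\theta_c=\omega(p)^c\,\widetilde I(\diag(p^c,\dots,p^c,1))$. Let $B_c=\diag(1,\dots,1,p^c)$. Conjugation by $\diag(p^c,\dots,p^c,1)$ turns $\theta_c$ into $\widetilde I(B_c)$, acting on the vectors fixed by $\tp K_c$. The coset $B_c\,\tp K_c$ consists of the forms for which the last basis vector is counted by $f_c^{n-1}$. So $f^{n-1}_c$ is the $K$-average of the normalized characteristic function of this coset, and its trace is $\tr\theta_c$.

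For $m=n$, let $\mathcal S_c$ be the space of functions on the row vectors in $(\Z/p^c)^n$. We regard them as functions on $\Q_p^n$ supported in $\Z_p^n$. The permutation representation of $K$ on $\mathcal S_c$ extends to the unimodular forms by
\[
(\rho(B)\varphi)(u)=p^{-cn/2}\sum_v\varphi(vB)\,\psi_0(p^{-c}u\,\tp v),
\]
and $\tr\rho(B)=f^n_c(B)$. So we may take $E_c(I)=(I\otimes\mathcal S_c)^K$ and $\theta_c=\widetilde I(1)\otimes\rho(1)$. Note that $(\rho(1)\varphi)(u)=p^{cn/2}\widehat\varphi(p^{-c}u)$. Evaluation at the vectors $(0,\dots,0,p^{c-j})$ identifies $E_c(I)$ with $\bigoplus_{j\le c}I^{K_j}$.

In both cases \eqref{reeder} gives $\dim E_c(I)=\binom{c-a+m}m$ for $c\ge a$, and $E_c(I)=0$ for $c<a$.

For $\xi\in E_c(I)$, consider the Rankin--Selberg integral of $\xi$ against the normalized spherical Whittaker function of $\GL_m$ with Satake parameter $X=(X_1,\dots,X_m)$. Evaluate it at $\frac12$, divide by $L(\frac12,I\times X)$, and call the result $\Xi(\xi)$. It is a symmetric power series in $X$. By Shintani's formula, the coefficients of the integral on Schur polynomials are, up to non-zero factors, the values of the components of $\xi$ on the diagonal torus. These values determine the restrictions of the components to the mirabolic subgroup. Hence $\Xi$ is injective.

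We have $\eps(I\times X)=\eps(I)^m(X_1\cdots X_m)^a$. In the integral for $\theta_c\xi$, make the change of variable by the central element $p^c$ of $\GL_m$. The functional equation \cite[Thm.~2.7]{JPS83} then reads, in both cases,
\begin{equation}\label{fe}
\Xi(\theta_c\xi)(X)=\omega(p)^c\,\eps(I)^m\,(X_1\cdots X_m)^{c-a}\,\Xi(\xi)(X^{-1}).
\end{equation}
It follows that $\Xi(\xi)$ is a polynomial of degree at most $c-a$ in each variable.

Let $A=\C[y_0,\dots,y_m]$, with each $y_j$ of degree $1$. Sending $y_j$ to the $j$-th elementary symmetric function identifies $A_{c-a}$ with the space of these symmetric polynomials. By dimensions, $\Xi:E_c(I)\to A_{c-a}$ is bijective. By \eqref{fe}, it transforms $\theta_c$ into $\omega(p)^c\eps(I)^m$ times the involution $\jmath:y_j\mapsto y_{m-j}$. The graded trace of $\jmath$ on $A$ is $\det(1-x\jmath\,|\,A_1)^{-1}=D_m(x)^{-1}$.
\end{proof}

\begin{lemma}\label{trivial}
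Let $\pi$ be a self-dual tempered representation of $\GL_{n-d}(\Q_p)$, with $2\le d\le n$, and let $I$ be the standard module of $\pi\times1_{\GL_d}$. If $I$ is replaced by $\pi\times1_{\GL_d}$, the series of Proposition~\ref{trace} is multiplied by $(1-x^2)^{[(d-1)/2]}$, and also by $1-(-1)^mx$ when $d$ is even.
\end{lemma}

\begin{proof}
The module $I$ is induced from $|\cdot|^{\frac{d-1}2},\dots,|\cdot|^{\frac{1-d}2}$, with $\pi$ inserted in the middle. No segment of $\pi$ is linked to $1$ or to $|\cdot|^{\pm1/2}$, so $\pi$ commutes with these characters. For $1\le i<d$ we may therefore replace the $i$-th and $(i+1)$-th characters by the twisted Steinberg subrepresentation of their product. This gives a proper submodule $I_i\subset I$, which is standard, with $a(I_i)=a(I)+1$. Moreover
\[
L(\tfrac12,I_i\times X)/L(\tfrac12,I\times X)=\prod_j(1-p^{i-d/2}X_j)=:\ell_i\in A_1 .
\]
The proof that $\Xi$ is bijective does not need self-duality, if one lets $\theta_c$ take values in the standard module of the dual. Applied to $I_i$, it shows that $\Xi$ maps $\bigoplus_cE_c(I_i)$ onto $\ell_iA$.

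Each $I_i$ lies in the kernel of $I\to\pi\times1_{\GL_d}$. So $\bigoplus_cE_c(\pi\times1_{\GL_d})$ is a quotient of $A/(\ell_1,\dots,\ell_{d-1})$. The $\ell_i$ are linearly independent, by Vandermonde, and $R(\pi\times1_{\GL_d};x)=x^{a(\pi)}(1-x)^{d-1}$. The two spaces thus have the same Hilbert series, and are equal. The lemma now follows from $\jmath(\ell_i)=(-p^{i-d/2})^m\ell_{d-i}$.
\end{proof}

\subsection{Transfer to classical groups}
In the rest of this section and in the next one, $H$ and $\chi$ are over $\Q_p$, with no sign condition. They define a twisted endoscopic datum. We view the parameters of $H$ as $n$-dimensional parameters of determinant $\chi$; in type ${\rm O}^\ast$ this involves a twist by $\chi$. In type O, functions on $H$ are taken invariant under the outer automorphism.

Let $f^H$ be a transfer of $f$. By \cite[Thm.~2.2.1]{Art13}, its stable trace $f^H(\psi)$ on a parameter $\psi$ is the twisted trace of $f$ on the corresponding representation of $\GL_n$. The stable orbital integrals of a function on $H(\Q_p)$ are determined by its stable traces on tempered parameters. With $m=2r-e$, define
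\begin{equation}\label{F}
F=\sum_cF_c\,x^c=\chi(-1)^rD_m(x)\sum_c\chi(p)^c\,(f^m_c)^H\,x^c .
\end{equation}

\begin{props}\label{Fprop}
{\rm(i)} If $\phi$ is tempered, then $F(\phi)=\eps(\phi)^ex^{a(\phi)}$.

{\rm(ii)} The constant term of $F$ on a Levi subgroup $\GL_k\times H'$ has the same stable orbital integrals as $G_k\otimes F'$. Here $F'$ is the series \eqref{F} for $H'$, and $G_k$ is supported on $\GL_k(\Z_p)$, where it equals
\[
(1-x^2)^{k+1}\sum_c|\{v\in(\Z/p^c)^k:\ gv=(-1)^ev\}|\,x^{2c},
\]
times $\chi(\det g)$ in type ${\rm O}^\ast$.

{\rm(iii)} Let $\psi=\phi\oplus\bigoplus_i\phi_i[d_i]$, where $\phi$ and the $\phi_i$ are self-dual and tempered, $n_i=\dim\phi_i$ and $d_i\ge2$. If some $\phi_i$ is ramified, then $F(\psi)=0$. If the $\phi_i$ are unramified of trivial determinant and at most one $n_i$ is odd, then $F(\psi)$ is $\eps(\phi)^ex^{a(\phi)}$ times the Euler factor at $p$ of $\prod_iZ_{n_i(d_i-1)}$.
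\end{props}

\begin{proof}
Part (i) follows from Proposition~\ref{trace}, as $\eps(\phi)^2=\chi(-1)$.

The permutation representation on $(\Z/p^c)^k$ is the sum of the representations induced from the $K_j$, for $j\le c$. Hence $\tr\tau(G_k)=\omega_\tau(-1)^eR(\tau;x^2)$ for every irreducible $\tau$, with $\tau\otimes\chi$ in place of $\tau$ on the right in type ${\rm O}^\ast$. Since $\eps(\tau)\eps(\tau^\vee)=\omega_\tau(-1)$, the two functions in (ii) have the same stable tempered traces, by (i).

The first assertion of (iii) follows from Lemma~\ref{speh} and the multiplicativity of $R$, since all the spaces $E_c$ vanish. For the second, write $\psi=\tau\oplus\psi'\oplus\tau^\vee$. Here $\tau$ is a sum of unramified characters of the groups $\GL_{d_i}$, with $[n_i/2]$ of them for each $i$, and $\psi'$ is $\phi$, or $\phi\oplus[d_i]$ if $n_i$ is odd. By (ii), each of these characters contributes $(1-x^2)^{d_i-1}$. Finally, $F'(\psi')$ is given by (i) or by Lemma~\ref{trivial}.
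\end{proof}

In type O we need a second expression for $F$. The element $-1\in H(\Q_p)$ acts on the packet of a tempered $\phi$ by the sign $\eps(\phi)/\eps(\chi)$; see \cite[\S10]{GGP}, and \cite{Xu} for the compatibility of Arthur's packets with central characters. So Proposition~\ref{trace} shows that $F$ has the same stable orbital integrals as
\begin{equation}\label{Fbis}
g\longmapsto\eps(\chi)^{1-n}D_{n-1}(x)\sum_c\chi(p)^c\,(f^{n-1}_c)^H(-g)\,x^c .
\end{equation}

\section{Orbital integrals at elements of finite order}\label{secorb}

Every connected reductive group over $\Q_p$ is given its canonical measure \cite[\S4]{Gro}. Orbital integrals are taken relative to connected centralizers, and the stable ones $\SOrb$ include the Kottwitz signs. We define
\[
S_p(\gamma;x)=\SOrb_\gamma(F).
\]

\subsection{Singular transfer}
The \emph{asymmetry} of a bilinear form $\delta$ is $\delta^{-1}\,\tp\delta$. Put $q_\delta(v)=\delta(v,v)$, and let ${\rm w}(q_\delta)$ be the Weil index of the nondegenerate quotient of $q_\delta$. Let $t\in H(\Q_p)$ be strongly regular. According to the type, the transfer is characterized by
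\begin{align*}
({\rm S})&&\SOrb_t(f^H)&=\textstyle\sum_\delta\Orb_\delta(f),\\
({\rm O}^\ast)&&\SOrb_t(f^H)&=\tfrac{|2|}2\textstyle\sum_\delta\chi(\det\delta)\,\Orb_\delta(f),\\
({\rm O})&&\SOrb_{-t}(f^H)&=u_H\,|\det(1+t)|^{1/2}\textstyle\sum_\delta{\rm w}(q_\delta)\,\Orb_\delta(f).
\end{align*}
Here $\delta$ runs over the classes of forms whose asymmetry is attached to $t$ as in \S\ref{euler}, and $u_H$ is a constant of modulus $1$. These are Waldspurger's transfer factors \cite{Wal}; the expression by a Weil index is in \cite{Li}.

Let us comment on the measures. The two centralizers are the norm one torus of $\Q_p[t]$, and carry the same measure. This is the normalization required by the Weyl integration formulas. Indeed, for a quadratic \'etale algebra $E/E^+$, the measures induced on $E^\times/E^{+\times}$ and on the kernel of the norm correspond under $z\mapsto z/\bar z$. The factor $|2|/2$ comes from the squaring map on the extra line.

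Now let $\gamma$ have finite order. A form $\delta$ with asymmetry $\sigma$ is an orthogonal sum $V_+\perp V_-\perp V'$, where $V_\pm={\rm Ker}(\sigma\mp1)$. It is symmetric on $V_+$ and alternating on $V_-$. Its connected automorphism group $I_\delta$ is the product of $\SO(V_+)$, $\Sp(V_-)$, and unitary or linear groups. Let ${\rm s}(\delta)$ be the Kottwitz sign of $I_\delta$. Let $\Delta(\gamma)$ be the finite set of classes of such forms, where in types S and O we require that $V_+$ have discriminant $\eta$.

In type O with $\alpha>0$, put
\[
\Orb^\sharp_\delta(f)=\int_{I_\delta\backslash\GL_n}\ \sum_{z\in\Q_p^\times/\Q_p^{\times2}}\eta'(z)|z|^\alpha\int_{V_-^\ast}f\bigl(\tp g(\delta+z\,\ell\otimes\ell)g\bigr)\,d\ell\,dg ,
\]
with $d\ell$ self-dual for $\delta$. For $\alpha=0$ put $\Orb^\sharp_\delta=\Orb_\delta$.

\begin{lemma}\label{sing}
With sums over $\delta\in\Delta(\gamma)$, we have
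\begin{align*}
({\rm S})&&\SOrb_\gamma(f^H)&=\textstyle\sum{\rm s}(\delta)\,\Orb_\delta(f),\\
({\rm O}^\ast)&&\SOrb_\gamma(f^H)&=\tfrac{|2|}2\textstyle\sum{\rm s}(\delta)\,\chi(\det\delta)\,\Orb_\delta(f),\\
({\rm O})&&\SOrb_{-\gamma}(f^H)&=u_H\,C\,|\det(1+\sigma\,|\,V_+\oplus V')|^{1/2}\textstyle\sum{\rm s}(\delta)\,{\rm w}(q_\delta)\,\Orb^\sharp_\delta(f).
\end{align*}
The constant $C$ only depends on $(\alpha,\eta')$, and equals $1$ if $\alpha=0$.
\end{lemma}

\begin{proof}
Let $T$ be an elliptic maximal torus of the connected centralizer $I_\gamma$. Take $t=\gamma\exp(-2X)$, with $X\in{\rm Lie}\,T$ small and regular. The forms attached to $t$ are the $\delta\exp X'$, with $\delta\in\Delta(\gamma)$ and $X'$ in one stable class of ${\rm Lie}\,I_\delta$. In the regular identities, apply Harish-Chandra descent to $I_\gamma$ and to the $I_\delta$, and expand in Shalika germs. We compare the terms which are homogeneous of degree $0$ in each component of $X$, there being one component for each factor of $I_\gamma$.

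For a group $I$ with elliptic torus $T$, the term of degree $0$ in the stable orbital integral of a function $\varphi$ on ${\rm Lie}\,I$ is the product of $\varphi(0)$, the Kottwitz sign, and a non-zero constant. This constant only depends on $T$ and on the motive of $I$. Indeed, up to a linear factor we may assume that the center is anisotropic. The germ of the zero orbit is then $(-1)^{{\rm rk}_{\Q_p}I}/\vol(T)$ for the positive Euler--Poincar\'e measure \cite{Rog,Kot88}. A stable class contains $|H^1(T)|/|H^1(I)|$ classes. Finally, $|H^1(I)|$ times the Euler--Poincar\'e measure is the canonical measure times a constant determined by the motive \cite[Thm.~5.5]{Gro}.

The factors of $I_\gamma$ and $I_\delta$ are inner forms of one another, with one exception in each type. The exceptional pair is $(\SO_{2\alpha+1},\Sp_{2\alpha})$ in type S and $(\Sp_{2\beta},\SO_{2\beta+1})$ in type ${\rm O}^\ast$. The two groups of each pair have the same motive, so the first two formulas follow.

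In type O the exceptional pair is $(\SO_{2\alpha},\Sp_{2\alpha})$. The transfer factor is a product over $V_-$ and $V_+\oplus V'$, and it is locally constant on the latter. Identify ${\rm Lie}\,\Sp(V_-)$ with the quadratic forms on $V_-$. Up to a constant, we need the term of degree $0$ in
\[
|\det X|^{1/2}\sum_{X'}{\rm w}(X')\,\Orb_{X'}(\varphi).
\]
The germ of a nilpotent orbit of dimension $2j$ has degree $-j$, and $|\det X|^{1/2}$ has degree $\alpha$. So this term is a combination of integrals over the orbits of dimension $2\alpha$, which are the orbits $\{z\,\ell\otimes\ell\}$. By the regular identity for $n=2\alpha$, it is a fixed multiple of the value of the transfer at $1$. Hence it is unchanged when $X$ is replaced by $zX$. Since ${\rm w}(zX')=\eta'(z){\rm w}(X')$, it is proportional to the combination defining $\Orb^\sharp$.
\end{proof}

To compute $S_p$, we use \eqref{F} in types S and ${\rm O}^\ast$, and \eqref{Fbis} in type O. The Gauss sum $f^n_c$ thus occurs in type S with $e=0$, and $f^{n-1}_c$ in the three other cases. Recall that
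\begin{equation}\label{lattices}
\Orb_\delta(f)=\sum_\Lambda f(\delta|_\Lambda)/\vol({\rm Stab}_{I_\delta}\Lambda),
\end{equation}
where $\Lambda$ runs over the lattices in $V=\Q_p^n$ modulo $I_\delta(\Q_p)$.

\subsection{A recurrence in the conductor}
Put $k=v_p(2N)$. Put $j=1$ if $p$ is odd, and $j=3$ if $p=2$.

\begin{lemma}\label{rec}
{\rm(i)} For $c\ge k+2$ we have $\Orb_\delta(f^n_{c+2})=p^{2\alpha}\Orb_\delta(f^n_c)$.

{\rm(ii)} For $c\ge2k+j$ we have $\Orb_\delta(f^{n-1}_{c+2})=p^{h-1}\Orb_\delta(f^{n-1}_c)$, and likewise for $\Orb^\sharp_\delta$.
\end{lemma}

\begin{proof}
(i) Suppose that $\delta$ is unimodular on $\Lambda$. The polar form of $q_\delta$ is $\delta(1+\sigma)$, and $q_\delta$ factors through $\Lambda/(\Lambda\cap V_-)$. The discriminant group of this quotient is the torsion of $\Lambda/(1+\sigma)\Lambda$, which is killed by $N$. Decompose the quotient into unary and binary Jordan blocks. The classical evaluation of Gauss sums shows that its normalized Gauss sum modulo $p^c$ only depends on the parity of $c$, for $c\ge k+2$. The lattice $\Lambda\cap V_-$ contributes the factor $p^{c\alpha}$.

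(ii) Let $B$ be $\delta$ or $\delta+z\,\ell\otimes\ell$, and let $\sigma_B$ be its asymmetry. Consider the set $U_c$ of pairs $(\Lambda,u)$, with $u\in V$, such that $B$ is integral on $\Lambda$ with determinant of valuation $c$, and
\[
B(u,\Lambda)+B(\Lambda,u)\subset\Z_p,\qquad p^cB(u,u)\in1+p^j\Z_p .
\]
The elements of $1+p^j\Z_p$ are squares. So for given $\Lambda$, there are $p^{c-j}f_c^{n-1}(B|_\Lambda)$ such $u$ modulo $\Lambda$. The orbital integral is therefore $p^{j-c}$ times the measure of $U_c$ modulo $I_\delta$, for the measure $|\det g|^{-1}du\,dg$, where $\Lambda=g\Z_p^n$. For $\Orb^\sharp_\delta$ one also integrates over $(z,\ell)$.

Let $(\Lambda,u)\in U_c$. Comparing indices, both duals of $\Lambda$ are equal to $\Lambda+\Z_pu$. Hence $\sigma_B\Lambda=\Lambda$ and $(\sigma_B-1)u\in\Lambda$. Write $u=u_++u''$, with $u_+\in V_+$ and $u''\in V_-\oplus V'$. The operator $\sigma_B$ is killed by $(Y-1)Q(Y)$, where $Q=(Y+1)(1+Y+\dots+Y^{N-1})$. So the projection onto $V_+$ is $Q(\sigma_B)/2N$, and it follows that $u''\in p^{-k}\Lambda$. If $h=0$, this shows that $U_c$ is empty for $c>k$, and we are done.

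Assume $h>0$ and $c\ge2k+j$. Then $p^cB(u_+,u_+)\in1+p^j\Z_p$ and $B(u_+,\Lambda)\subset p^{-k}\Z_p$. Let $g_u$ act by $p$ on $u_+$ and trivially on its orthogonal. We have
\[
B(g_uv,g_uv')-B(v,v')=(p^2-1)\,\frac{B(v,u_+)B(u_+,v')}{B(u_+,u_+)}\in p^{c-2k}\Z_p\qquad(v,v'\in\Lambda),
\]
and $g_u$ is self-adjoint. So $(\Lambda,u)\mapsto(g_u\Lambda,g_u^{-1}u)$ maps $U_c$ to $U_{c+2}$. The same computation with $g_u^{-1}$ gives an inverse map. This bijection commutes with $I_\delta$ and does not depend on $(z,\ell)$. It multiplies $du$ by $p^h$ and $|\det g|^{-1}$ by $p$. The orbital integral is thus multiplied by $p^{h+1}p^{-2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{local} (ii)}\label{bad}
The bound on the degree follows from Lemmas~\ref{sing} and~\ref{rec}. It remains to compute finitely many orbital integrals and, in type O, the constants $u_H$ and $C$.

A lattice $\Lambda$ which contributes is stable under the asymmetry. So it lies between $\bigoplus\Lambda_i$ and $p^{-l}\bigoplus\Lambda_i$, where $l$ is explicitly bounded and the $\Lambda_i$ are lattices over the rings of integers in the isotypic components of $\sigma$. These are symmetric, alternating or hermitian lattices for $\delta$, with bounded scale and determinant. This remains true for $\Orb^\sharp_\delta$, because $2\delta=B-\tp B$ on $V_-$. Such lattices fall into an explicit finite list of classes, and the volumes of their stabilizers are local densities. So \eqref{lattices} is a computable finite sum, exactly as in \cite[\S3.2]{Tai}. For $\Orb^\sharp_\delta$, the inner integral is that of a locally constant function of $\ell$ with compact support.

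Consider now type O, and let $c_0=a(\chi)$. It is the smallest conductor exponent of a tempered parameter of $H$. The Plancherel measure is constant on packets \cite{DG}, so Proposition~\ref{Fprop}~(i) gives $F_{c_0}(1)>0$. By \eqref{Fbis} and Lemma~\ref{sing} with $\gamma=1$, this number is $u_H$ times a computable quantity. Since $|u_H|=1$, this determines both $u_H$ and $F_{c_0}(1)$. By \eqref{F} and Lemma~\ref{sing} with $\gamma=-1$, we also have
\begin{equation}\label{calib}
F_{c_0}(1)=\chi((-1)^rp^{c_0})\,u_H\,C(r,\chi)\,\Orb^\sharp_J(f^n_{c_0}).
\end{equation}
This determines $C(r,\chi)$, for every pair $(r,\chi)$.\qed

\subsection{Proof of Theorem~\ref{local} (i)}
Here $p\nmid N$, so $k=0$ and $j=1$. A lattice which contributes is an orthogonal sum $\Lambda_+\perp\Lambda_-\perp\Lambda'$, where $\Lambda_-$ and $\Lambda'$ are unimodular. Such $\Lambda_-$ and $\Lambda'$ are unique up to isomorphism and have hyperspecial stabilizers. So they contribute a factor $1$ to ${\rm s}(\delta)\Orb_\delta$.

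\emph{Type {\rm S} with $e=0$.} The lattice $\Lambda_+$ is unimodular too. It exists if and only if $\eta$ is unramified, and it is then unique. The form $q_\delta$ is the sum of the zero form of rank $2\alpha$ and of a unimodular form of discriminant $\eta'$. Hence $f^n_c(\delta|_\Lambda)=(\eta'(p)p^\alpha)^c$, which gives the first line of the table.

In the other cases, let $o_c$ be the contribution of $V_+$ to ${\rm s}(\delta)\Orb_\delta(f^{n-1}_c)$. By Lemma~\ref{rec} it is enough to find $o_0$, $o_1$ and $o_2$. We have $o_0=1$ if $V_+$ contains a unimodular lattice, and $o_0=0$ otherwise. For $c\ge1$ we need $\Lambda_+\simeq U\perp\langle p^c\rangle$ with $U$ unimodular, and then $f_c^{n-1}=2$. Thus $o_1=2\,{\rm s}(\delta)/\vol\SO(\Lambda_+)$. For $c=2$, the pairs $(\Lambda_+,u\bmod\Lambda_+)$ correspond bijectively to the pairs formed by the unimodular lattice $\Lambda_++\Z_p\,pu$ and the vector $pu$ modulo $p$. So $o_2$ is the number of vectors of norm $1$ in a quadratic space of dimension $h$ over $\mathbb F_p$.

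\emph{Type {\rm S} with $e=1$.} Here $h=2\beta$. If $\eta$ is unramified, then
\[
(o_0,o_1,o_2)=(1,\ 0,\ p^{2\beta-1}-\eta(p)p^{\beta-1}).
\]
If $\eta$ is ramified, then $\SO(\Lambda_+)$ contains a special parahoric subgroup with index $2$ when $c=1$, so $(o_0,o_1,o_2)=(0,1,0)$. In each case only one $\delta$ contributes, and we obtain the second line.

\emph{Type {\rm O}.} The numbers $o_c$ are the same. The space $V_-$ now contributes $C\,\Orb^\sharp_J(f^{2\alpha}_0)$, computed in rank $2\alpha$. This is zero if $\eta'$ is ramified, since $F_0$ then has vanishing traces. If $\eta'$ is unramified, it equals $1$ by \eqref{calib}, because \eqref{Fbis} and $o_0=1$ give $F_0(1)=u_H$ in rank $2\alpha$. In this last case, the $c$ which occur have the parity of $a(\chi)$, and ${\rm w}(q_\delta)={\rm w}(\langle p^c\rangle)$. So the third line holds up to a constant of modulus $1$ which does not depend on $\gamma$. The constant is $1$, since $F_{c_0}(1)>0$.

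\emph{Type ${\rm O}^\ast$.} Here $h=2\beta+1$. For each $c$, the spaces $V_+$ to be considered are labelled by the Legendre symbol $t=\pm1$ of $(-1)^\beta p^{-c}\det\Lambda_+$. For $c=1$, the Kottwitz sign is $t$, and the orders of the reductive quotients give $2/\vol\SO(\Lambda_+)=p^\beta+t$. Hence
\[
(o_0,o_1,o_2)=(1,\ tp^\beta+1,\ p^{2\beta}+tp^\beta).
\]
This is also valid for $\beta=0$. On $V_-\oplus V'$ the form $\delta(1-\sigma)$ is alternating, so $\delta$ and $1-\sigma$ have the same determinant there modulo squares. By \eqref{F} and Lemma~\ref{sing}, the weight of $o_c$ is $\frac12\chi((-1)^rp^c\det\delta)$. It equals $\frac12$ if $\chi$ is unramified, and $\frac12t\chi(P)$ otherwise. Summing over $t$ and $c$ gives
\[
(\chi(P)p^\beta x)^{a(\chi)}\,\frac{1+x}{1-p^{2\beta}x^2}.
\]
Multiplying by $D_{2r}(x)$, we get the last line.\qed

\section{The trace formula}\label{secglobal}

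We return to the global setting. Let $F_M=\bigotimes_pF_{v_p(M)}$, where for $F_0$ we take the unit of the unramified Hecke algebra at the primes where $\chi$ is unramified. Let $f_W$ be the average of the pseudo-coefficients of the discrete series of $H(\R)$ with infinitesimal character $W$. In type O these form two packets, exchanged by the outer automorphism. To prove Theorem~\ref{global} we compute in two ways
\begin{equation}\label{disc}
\sum_{M\ge1}M^{-s}\tr\bigl(f_W\otimes F_M\,\big|\,L^2_{\rm disc}(H(\Q)\backslash H(\mathbb A))\bigr).
\end{equation}

\subsection{The geometric side}
Arthur's formula \cite[Thm.~6.1]{Art89} expresses each trace as a sum of the shape \eqref{T}. In it, the coefficient of $\Phi_L(\gamma,W)$ is a sum over the rational classes in the stable class $\gamma$. Each term is the Euler--Poincar\'e volume of the centralizer, multiplied by the orbital integral of the constant term $(F_M)_L$.

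As $\gamma$ is elliptic over $\R$, every non-trivial endoscopic character of its centralizer is non-trivial at the real place, where the data are stable. So only the stable term remains in Kottwitz's stabilization of this sum \cite{Kot86,Kot88}; compare \cite{GP}. By the volume formula \cite[Thm.~9.9]{Gro}, the coefficient for $L=H$ is
\[
|\Pi_H|\,\tau(H)\,2^{-r}\,\iota(\gamma)^{-1}L(\gamma)\prod_p\SOrb_\gamma(F_{v_p(M)}).
\]
Every form in the support of $f^m_c$ has its asymmetry in $K$. So this coefficient vanishes unless the eigenvalues of $\gamma$ are algebraic integers, and then $\gamma$ has finite order by Kronecker's theorem. Summing over $M$ gives \eqref{massH}.

For general $L$ we apply Proposition~\ref{Fprop}~(ii). For $k\le2$, an $\R$-elliptic class of finite order of $\GL_k(\Q)$ meets each $\GL_k(\Z_p)$ in a single conjugacy class, and $\mu(g)$ is the Euler characteristic of the centralizer of $g$ in $\GL_k(\Z)$. This gives \eqref{massGL}. Hence \eqref{disc} equals ${\rm T}^e(W,\chi;s)$.

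\subsection{The spectral side}
The proper endoscopic transfers of $f_W$ vanish. So the traces in \eqref{disc} are given by the stable multiplicity formula \cite[Thm.~4.1.2]{Art13}. Since $W$ is regular, only the discrete parameters $\psi=\bigoplus_{i=1}^k\pi_i[d_i]$ with infinitesimal character $W$ occur. The term of $\psi$ is
\[
2^{1-k}\,m_\psi\,\eps_\psi(s_\psi)\,f_W(\psi_\infty)\,F_M(\psi),
\]
where $m_\psi=2$ in type O and $m_\psi=1$ otherwise.

By \cite{AMR}, the packet of $\psi_\infty$ is an Adams--Johnson packet. Its Euler--Poincar\'e characteristic is computed in \cite[\S4.2]{Tai}. It gives $m_\psi f_W(\psi_\infty)=(-1)^{q(L^\ast)}$, where $L^\ast$ is the quasi-split form of the Levi subgroup attached to $\psi_\infty$. This group has $[n_i/2]$ unitary factors in $d_i$ variables for each $i$. If $n_i$ is odd, it also has a split factor of type B or C and of rank $[d_i/2]$. So $q(L^\ast)$ is the integer \eqref{q}.

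Let $W_i$ and $\chi_i$ be the infinitesimal and central characters of $\pi_i$. At most one $n_i$ is odd, by regularity. All the $\pi_{i,p}$ are tempered; see \cite{Car} and \cite[Thm.~2.1.1]{BLGGT}. So Proposition~\ref{Fprop}~(iii) applies. It shows that $\psi$ contributes only if every $\pi_i$ with $d_i>1$ has conductor $1$, which forces $\chi_i=1$. In that case
\[
\sum_MF_M(\psi)M^{-s}=\prod_{d_i=1}\eps_f(\pi_i)^e\operatorname{cond}(\pi_i)^{-s}\prod_{d_i>1}Z_{n_i(d_i-1)} .
\]

Finally, $\eps_\psi(s_\psi)$ is the product of the $\eps(\frac12,\pi_i\times\pi_j)^{\min(d_i,d_j)}$ over the pairs with $d_i$ even and $d_j$ odd \cite[(1.5.6)]{Art13}. For such a pair $\pi_i$ has conductor $1$, so the finite part of the root number is $\eps_f(\pi_j)^{n_i}$. Its archimedean part is the product of the $(-1)^{y+z+1/2}$, over the $(y,z)\in W_i\times W_j$ with $y+z>0$. The finite parts multiply to $\prod_{d_j=1}\eps_f(\pi_j)^\nu$. In type S this changes $e$ into $e+\nu$. In the other types it equals $\chi_\infty(-1)^{\nu/2}$, because $\eps_f(\pi_j)^2=\chi_{j,\infty}(-1)$. Grouping the $\psi$ by decompositions gives Theorem~\ref{global}.\qed

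\subsection{Proof of Corollary~\ref{cor}}
If $\frac12\notin W$, every $n_i$ is even. So the recursion only involves series $\N^0$ of type S, level one counts, and powers of $\zeta(2s)^{-1}$. By Theorem~\ref{local}, up to the Euler factors at $p\le n+1$, the series ${\rm m}_H(\gamma;s)$ is a multiple of
\[
L(s-\alpha,\eta')\,\zeta(s)^{-1}\zeta(2s)^{-r}.
\]
With \eqref{massGL}, this proves the first assertion.

For $M$ prime to $(n+1)!$, only the constant terms of the excluded factors matter, and the multiple is the level one mass of $\gamma$. The tables give the sum of these masses for each characteristic polynomial, but at most one term of this sum is non-zero. Indeed, $\det\delta$ must have even valuation at every $p$. This determines $\eta$ up to the sign of the discriminant, which is fixed by ellipticity. One finds that $\eta'$ is the character of discriminant $(-1)^{r-\alpha}\det(1-\gamma\,|\,{\rm Im}(\gamma-1))$.\qed

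\section{Comparison with known results}\label{secex}

Write $\chi_D$ for the quadratic character of discriminant $D$.

\subsection{The case $n=2$}
Let $W=\{\pm\frac w2\}$ with $w$ odd, and $e=0$. The classes which contribute have order $1$, $2$ or $3$. The corresponding forms $q_\delta$ are $0$, $\pm(y^2+z^2)$ and $\pm(y^2+yz+z^2)$. For $c\ge1$, the Gauss sums for the two signs cancel at the ramified prime. Theorem~\ref{global} gives
\begin{multline*}
\N^0(W,1;s)=\frac{\frac w{12}\,\zeta(s-1)-\frac14\chi_{-4}(w)L(s,\chi_{-4})-\frac13\chi_{-3}(w)L(s,\chi_{-3})}{\zeta(s)\zeta(2s)}\\
-\frac{\zeta(2s-1)}{2\,\zeta(2s)^2}+\frac{\delta_{w=1}}{\zeta(s)} .
\end{multline*}
This is Martin's formula \cite{Mar} for the dimension of ${\rm S}^{\rm new}_{w+1}(\Gamma_0(M))$.

\subsection{The case $n=4$ and prime conductor}
Let $W=\{\pm\frac32,\pm\frac12\}$, and let $p\ge7$ be prime. With the level one masses of $\SO_5$, the coefficient of $p^{-s}$ in ${\rm T}^0$ is
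\begin{multline*}
t_p=\frac{p^2-1}{2880}+\frac{\chi_{-4}(p)p-1}{96}+\frac{\chi_{-3}(p)p-1}{72}+\frac{1-\chi_5(p)}5+\frac{1-\chi_8(p)}8\\
+\frac{1-\chi_{12}(p)}{24}-\frac{p-1}{24}+\frac{1-\chi_{-4}(p)}8+\frac{1-\chi_{-3}(p)}{12}.
\end{multline*}
Theorem~\ref{global} reads $\N(3,2,1,0;p)=t_p+\frac12\epsilon_p-1$, where $\epsilon_p$ is the sum of the root numbers of the newforms of weight $4$ and level $p$. For $p=7$ we have $t_p=\frac12$ and $\epsilon_p=1$, which gives $0$. For $p=61$ we have $t_p=\frac12$ and $\epsilon_p=3$, which gives $1$. This agrees with the known non-lift paramodular form of weight $3$ and level $61$ \cite{PY}.

\end{document}
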